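\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
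\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\qu}{\mathrm{qu}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Flops of compact Calabi--Yau threefolds and stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every flop of a smooth projective threefold is a wall-crossing in the space of Bridgeland stability conditions on its whole derived category. Hence all minimal models of a Calabi--Yau threefold parametrize stable objects in one connected component of this space. For Atiyah flops we also lift the quantum corrected central charges, when they converge, around the conifold locus. The main tool induces stability conditions along functors which preserve phases only approximately.
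\end{abstract}

\maketitle

\section{Introduction}

Birational Calabi--Yau threefolds are related by flops \cite{Kol}, and their derived categories are equivalent \cite{Br1}. Mirror symmetry predicts more. The K\"ahler cones of all the birational models should be regions of a single moduli space, namely the complex moduli space of the mirror \cite{AGM}. Passing from one model to another should therefore be a continuous change of stability condition on one category.

This picture has been established near the flopping curves. Toda \cite{To1} and Hirano--Wemyss \cite{HW} described the stability conditions on complexes supported on these curves. Fan--Hong--Lau--Yau \cite{FHLY} studied the mirror operation, which they call the A-flop. For the deformed conifold they realized it as a change of stability condition on a Fukaya category. For their compact example, Schoen's threefold, they treated Lagrangian fibrations but not stability conditions.

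In this paper we treat all compact threefolds. We write $\Stab(X)$ for the space of stability conditions on $D^b(X)$ which have the support property for the full numerical Grothendieck group. In Section \ref{sec:component} we construct a component $\Stab^\circ(X)$ which contains the large volume limits in the ample cone.

Let $f:X\to Y$ be a flopping contraction of a smooth projective threefold. Let $f^\dagger:X^\dagger\to Y$ be its flop and $\Psi:D^b(X)\to D^b(X^\dagger)$ the flop functor. Let $H$ be the pull-back of a very ample divisor on $Y$. We identify $N^1(X)$ with $N^1(X^\dagger)$. Let $\mathfrak A\subset N^1(X)_\R$ be the non-empty open set of classes $B$ such that $B\cdot C_i<0$ for every contracted curve $C_i$, and $B\cdot C>-1$ for every one-dimensional scheme-theoretic fiber $C$. Fix an algebraic class $\gamma=1+\gamma_2+\gamma_3$ with $\gamma_j\in H^{2j}(X,\C)$, for instance $1$ or the Gamma class of a Calabi--Yau threefold.

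\begin{thm}\label{thm:A}
For every compact set $K\subset\mathfrak A+iN^1(X)_\R$ there is $N_0$ such that the central charges
\[
Z_T(E)=\int_Xe^{-T}\ch(E)\,\gamma,\qquad T=t+iNH,\quad t\in K,\quad N\geq N_0,
\]
lift to a continuous family $\sigma_T\in\Stab(X)$ with the following properties.
\begin{enumerate}
\item If $\Im t$ is $f$-ample, the stable objects of phase $0$ with the class of a point are exactly the sheaves $\cO_x$ for $x\in X$.
\item If $\Im t$ is $f^\dagger$-ample, they are exactly the objects $\Psi^{-1}\cO_x$ for $x\in X^\dagger$.
\item $\sigma_T\in\Stab^\circ(X)$ and $\Psi\sigma_T\in\Stab^\circ(X^\dagger)$.
\end{enumerate}
\end{thm}

There is no assumption on the normal bundles, the lengths or the number of the flopping curves. The global consequence is the following.

\begin{thm}\label{thm:B}
Let $X$ and $X'$ be birational smooth projective Calabi--Yau threefolds. Every equivalence $D^b(X)\to D^b(X')$ composed of flop functors and their inverses maps $\Stab^\circ(X)$ onto $\Stab^\circ(X')$. In particular, for some $\sigma\in\Stab^\circ(X)$ the stable objects of phase $0$ with the class of a point are parametrized by $X'$.
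\end{thm}

This applies to Schoen's threefold and all its minimal models. For Atiyah flops we can use the exact central charge $Z^\qu$ of \eqref{eq:quantum}, which includes the genus zero instanton corrections.

\begin{thm}[see Theorem \ref{thm:atiyah}]\label{thm:C}
Suppose that $X$ is Calabi--Yau and that its genus zero Gopakumar--Vafa invariants grow at most exponentially. Suppose that $f$ is extremal and contracts disjoint $(-1,-1)$-curves $C_j$ of one primitive class $C$. Then for $N\gg0$ the charge $Z_X^\qu$ lifts to $\Stab(X)$, and the lift continues across the wall to the family of $X^\dagger$ with charge $Z^\qu_{X^\dagger}$. The monodromy around $T\cdot C=0$ is the product of the spherical twists along the sheaves $\cO_{C_j}(-1)$.
\end{thm}

Theorem \ref{thm:C} is a compact version of the wall-crossing behind \cite[Theorem 1.3]{FHLY}. We work on the side of coherent sheaves and near infinity in the direction $H$. We do not prove that the mirror stable objects are special Lagrangians.

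Stability conditions on all projective manifolds were constructed by Li \cite{Li2}, who restricts them from projective space; see also Cheng--Feyzbakhsh \cite{CF}. The preprint \cite{OAI} obtains prescribed central charges and the full support property on threefolds with trivial canonical bundle. These constructions require a large ample class, whereas the flopping curves have volume zero on the wall. Toda \cite{To3} asked whether the steps of the minimal model program are wall-crossings. He treated extremal contractions of surfaces, and of threefolds subject to a conjectural inequality. Limits of stability conditions along crepant contractions of K3 surfaces are studied by Chou \cite{Chou}.

Our proof has three parts. First, Polishchuk \cite{Pol} and Macr\`i--Mehrotra--Stellari \cite{MMS} induce stability conditions along a functor whose monad never lowers phases. This hypothesis fails for the noncommutative resolution of $Y$. We show that it suffices for the monad to lower phases by a small amount (Theorem \ref{thm:induce}). Second, we apply this to relative tilting bundles in any dimension (Theorem \ref{thm:lift}). The passage from products of curves to projective spaces is Li's idea \cite{Li2}, and the inequality used for products comes from Liu \cite{Liu}. Third, we glue the resulting families by a uniqueness statement (Proposition \ref{prop:unique}). It is a relative version of a result of Li \cite{Li1}, which builds on Fu--Li--Zhao \cite{FLZ}. We prove the versions that we need.

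\section{Review on stability conditions and flops}

\subsection{Deformation of stability conditions}
All varieties are connected, smooth and projective over $\C$, except for the base $Y$ of a contraction. Let $\Lambda_X$ be the numerical Grothendieck group of $X$, with a fixed norm. The support property for $\sigma=(Z,\cP)$ says that $\|E\|\leq C|Z(E)|$ for all semistable $E$. The same bound then holds, with another constant, for all objects whose phases lie in an interval of a given length less than $1$.

We write $\phi^\pm(E)$ for the extreme phases of $E$, and $E_{>\phi}\to E\to E_{\leq\phi}$ for its truncations. The distance $d(\cP,\cP')$ is the supremum of $|\phi^\pm(E)-\phi'^\pm(E)|$. \emph{Rotating by} $\theta$ multiplies $Z$ by $e^{i\pi\theta}$ and adds $\theta$ to all phases.

\begin{thm}[\cite{Br2}, {\cite[Appendix A]{BMS}}, \cite{Bay}]\label{thm:deform}
\leavevmode
\begin{enumerate}
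\item The map $\sigma\mapsto Z$ is a local homeomorphism. Two stability conditions with the same central charge and $d(\cP,\cP')<1$ are equal.
\item Let $Q$ be a quadratic form which is non-negative on $\sigma$-semistable objects and negative definite on $\ker Z$. Then every simply connected family of central charges which contains $Z$, and whose kernels are negative definite for $Q$, lifts to stability conditions through $\sigma$. The form $Q$ is non-negative on the semistable objects of each of them.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:path}
Let $\sigma_s$, $s\in[0,1]$, be a path of stability conditions with $Z_s$ affine in $s$.
\begin{enumerate}
\item Fix $E\neq0$. For all but finitely many $s$, the derivative of $\phi_s^\pm(E)$ equals $\frac1\pi\Im(\dot Z_s(F)/Z_s(F))$ for some $\sigma_s$-semistable $F$.
\item Let $Q$ be negative semi-definite on every $\ker Z_s$ and non-negative on $\sigma_0$-semistable objects. Then $Q$ is non-negative on $\sigma_s$-semistable objects for every $s$.
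\end{enumerate}
\end{lemma}

\begin{proof}
The mass of $E$ is bounded along the path, so its Harder--Narasimhan factors have finitely many classes. The arguments of two such classes agree either identically or at finitely many $s$. This gives (1). For (2), subdivide the path so that on each piece one form $Q_1$ satisfies the hypotheses of Theorem \ref{thm:deform}(2). Apply that theorem to $Q+\epsilon Q_1$ and let $\epsilon\to0$.
\end{proof}

\subsection{Tilting bundles and flops}\label{sec:tilting}
Let $\pi:X\to P$ be a morphism to a product of projective spaces. Let $\cD_0\subset D^b(X)$ consist of the objects supported on finitely many fibers. For a vector bundle $G$ put $\Phi_G=R\pi_*(G^\vee\otimes-)$. We call $G$ \emph{tilting over $P$} if $\cR=\Phi_G(G)$ is a sheaf and $\Phi_G$ induces an equivalence $D^b(X)\simeq D^b(\operatorname{coh}\cR)$. In this case
\[
\cB_G=\{F\in\cD_0:\Phi_GF\text{ is a sheaf}\}
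\]
is a heart of finite length in $\cD_0$. For example, if $\pi$ is finite then $\cO_X$ is tilting, and its heart consists of the zero-dimensional sheaves.

For a flopping contraction we take $\pi$ to be the composition $X\to Y\subset\bP^n$ given by $H$.

\begin{thm}[\cite{Br1,Chen,VdB}]\label{thm:flop}
Let $f:X\to Y$ be a flopping contraction of a threefold.
\begin{enumerate}
\item For $p=0,-1$ the category ${}^p\!\Per(X/Y)$ of perverse sheaves is a tilt of $\Coh X$ at a torsion pair. It corresponds to $\operatorname{coh}\cR$ for a suitable tilting bundle.
\item The simple objects of ${}^0\!\Per(X/Y)\cap\cD_0$ are the points outside the exceptional locus, the sheaves $\cO_{C_i}(-1)$, and the objects $\omega_C[1]$ for the one-dimensional scheme-theoretic fibers $C$.
\item The functor $\Psi$ with kernel $\cO_{X\times_YX^\dagger}$ is an equivalence, and it maps ${}^0\!\Per(X/Y)$ onto ${}^{-1}\!\Per(X^\dagger/Y)$.
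\end{enumerate}
\end{thm}

For $F\in\cD_0$ and $t\in N^1(X)_\C$, write $t\cdot F=t\cdot\ch_2(F)$. Riemann--Roch gives $\ch_3(F)=\chi(F)$ and $\chi(E,F)=\rk(E)\chi(F)-c_1(E)\cdot F$. The functor $\Psi$ preserves $\chi(-,-)$. It preserves $\rk$ and $c_1$ because it is the identity in codimension one. Hence
\begin{equation}\label{eq:fiberclass}
\chi(\Psi F)-t\cdot\Psi F=\chi(F)-t\cdot F\qquad(F\in\cD_0).
\end{equation}

\section{Inducing and comparing stability conditions}

\subsection{Deformation inside a sector}
We first extend Bridgeland's deformation theorem to a large range. Related convexity statements appear in \cite{Li1}.

\begin{lemma}\label{lem:sector}
Let $\sigma_0=(Z_0,\cP_0)$ be a stability condition, $W$ a central charge and $0<\theta<1/2$. Suppose that the ratios $W(E)/Z_0(E)$, for $\sigma_0$-semistable $E$, lie in a compact subset of the open sector $|\arg z|<\pi\theta$. Then there is a stability condition $(W,\cP)$ with $d(\cP,\cP_0)\leq\theta$.
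\end{lemma}

\begin{proof}
For small $c>0$ the two forms
\[
Q_\pm=\pm\Im\big(e^{\pm i\pi\theta}Z_0\overline W\big)-c\|\cdot\|^2
\]
are non-negative on $\sigma_0$-semistable objects. Consider the convex set of pairs $(s,\mu)\neq(0,0)$ with $s\geq0$ and $|\arg\mu|\leq\pi\theta$, where $\mu=0$ is allowed. On the kernel of $sW+\mu Z_0$ either $Z_0=0$ or $W=-\mu Z_0/s$. In both cases $Q_\pm$ is negative definite there. So this family lifts, and $Q_\pm\geq0$ on all its semistable objects. Over $s=0$ the lift consists of rotations and rescalings of $\sigma_0$.

On the segment from $e^{i\pi\theta}Z_0$ to $W$ we have $\Im(\dot Z\overline Z)=-\Im(e^{i\pi\theta}Z_0\overline W)\leq0$ on semistable objects. By Lemma \ref{lem:path}(1), $\phi^\pm\leq\phi_0^\pm+\theta$. The segment from $e^{-i\pi\theta}Z_0$ gives $\phi^\pm\geq\phi_0^\pm-\theta$.
\end{proof}

\subsection{Approximate induction}
Let $\Phi:D^b(X)\to D^b(P)$ be a Fourier--Mukai functor, where $P$ is any variety. Assume that the image of its left adjoint $\Phi^L$ split-generates $D^b(X)$. In particular $\Phi E=0$ implies $E=0$. For $\delta=0$ the next theorem is essentially contained in \cite{Pol,MMS}.

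\begin{thm}\label{thm:induce}
Let $(Z',\cP')\in\Stab(P)$ and $0\leq\delta\leq1/10$. Suppose that
\[
\Phi\Phi^L\,\cP'(>\phi)\subset\cP'(>\phi-\delta)\qquad\text{for all }\phi.
\]
Then there is a stability condition $(Z,\cP)$ on $D^b(X)$ with $Z=Z'\circ\Phi$ and
\begin{equation}\label{eq:close}
|\phi^\pm(E)-\phi'^\pm(\Phi E)|\leq2\delta\qquad(E\neq0).
\end{equation}
If $\Phi=\bigoplus\Phi_j$, then $\|\Phi_jE\|\leq C|Z(E)|$ for semistable $E$. Thus $(Z,\cP)\in\Stab(X)$ whenever the $\Phi_j$ are jointly injective on $\Lambda_X$.
\end{thm}

\begin{proof}
\emph{Step 1: approximate cuts.} Put $\cV_\phi=\{E:\Phi E\in\cP'(\leq\phi)\}$ and $\cU_\phi={}^\perp\cV_\phi$. We claim that $(\cU_\phi,\cV_\phi)$ is a bounded t-structure with
\begin{equation}\label{eq:U}
\Phi\,\cU_\phi\subset\cP'(>\phi-\delta).
\end{equation}
Consider the t-structure on $D_{\mathrm{qc}}(X)$ generated by $\Phi^L\cP'(>\phi)$ \cite{AJS}. Let $U\to E\to V$ be the truncation triangle of $E\in D^b(X)$. The functor $\Phi$ commutes with direct sums, so $\Phi U$ lies in the cocomplete aisle generated by $\cP'(>\phi-\delta)$. By adjunction, $\Phi V$ is right orthogonal to $\cP'(>\phi)$.

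Choose a bounded t-structure on $D^b(P)$ with Noetherian heart $\mathcal N$, whose aisle $\cD^{\leq0}$ satisfies
\[
\cP'(>\phi-\delta)\subset\cD^{\leq0},\qquad\cD^{\leq-1}\subset\cP'(>\phi).
\]
To find it, rotate $(Z',\cP')$ so that the phase $\phi-\frac12$ becomes $0$, and deform the central charge slightly to take values in $\mathbb Q[i]$. The resulting heart is Noetherian by \cite[Proposition 5.0.1]{AP}. This t-structure extends to $D_{\mathrm{qc}}(P)$ with heart $\operatorname{Ind}\mathcal N$, in which $\mathcal N$ is closed under subobjects \cite[Proposition 2.13]{AGH}.

In the extended t-structure, $\Phi U$ lies in degrees $\leq0$ and $\Phi V$ in degrees $\geq0$. Therefore $\Phi U$ is bounded, $H^j(\Phi U)=H^j(\Phi E)$ for $j<0$, and $H^0(\Phi U)\subset H^0(\Phi E)$. It follows that $\Phi U\in D^b(P)$. By adjunction and split-generation, $\Hom^*(F,U)$ is finite-dimensional for every $F\in D^b(X)$. Hence $U\in D^b(X)$ by \cite{BvdB}. So the t-structure restricts to $(\cU_\phi,\cV_\phi)$, and \eqref{eq:U} holds. If $\Phi E\in\cP'(>\phi)$, then $\Phi V\in\cP'(>\phi)$ by \eqref{eq:U}, so $V=0$. This proves boundedness.

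\emph{Step 2: an exact cut.} The heart $\cH=\cU_0\cap\cV_1$ has the torsion pair
\[
\cT_0=\cU_\delta\cap\cV_1,\qquad\cE=\cU_0\cap\cV_\delta.
\]
We have $\Phi\cT_0\subset\cP'(0,1]$ and $\Phi\cE\subset\cP'(-\delta,\delta]$. By the support property, $\Re Z$ is positive on the non-zero objects of $\cE$ and takes only finitely many values there below any given bound. Let
\[
\cF=\{E\in\cE:\Im Z(A)\leq0\text{ for all subobjects }A\subset E\text{ in }\cH\}.
\]
It is closed under subobjects and extensions. The quotients of a given $E\in\cH$ which lie in $\cE$ have bounded $\Re Z$. Choose a quotient in $\cF$ with maximal $\Re Z$. Its kernel has no non-zero quotient in $\cF$. So $\cF$ is the torsion-free class of a torsion pair $(\cT,\cF)$ in $\cH$.

We show by induction on $\Re Z(E)$ that $\Im Z(E)>0$ for $0\neq E\in\cT\cap\cE$. Since $E\notin\cF$, it has a subobject $A$ with $\Im Z(A)>0$. Let $\bar A\subset E$ be the preimage of the $\cT_0$-part of $E/A$. Then $\Im Z(\bar A)\geq\Im Z(A)>0$. The quotient $E/\bar A$ lies in $\cT\cap\cE$ and has smaller $\Re Z$, so $\Im Z(E/\bar A)\geq0$. This proves the assertion.

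Every object of $\cT$ is an extension of an object of $\cT\cap\cE$ by an object of $\cT_0$. Hence $Z$ is a stability function on the tilted heart $\cA=\langle\cF[1],\cT\rangle$. We have $\cA\subset\cU_0\cap\cV_{1+\delta}$, and $(\cA\cap\cU_a,\cA\cap\cV_a)$ is a torsion pair in $\cA$ for each $a\in[\delta,1]$.

\emph{Step 3: Harder--Narasimhan filtrations.} For $A\in\cA$ let $0\to A'\to A\to A''\to0$ be the decomposition for $a=1/2$. Then
\begin{equation}\label{eq:halves}
\Phi A'\in\cP'(\tfrac12-\delta,1+\delta],\qquad\Phi A''\in\cP'(-\delta,\tfrac12].
\end{equation}
Both intervals have length less than $1$. Fix $E\in\cA$ and $R>0$, and let $A\subset E$ satisfy $\Re Z(A)\leq R$. Both $A'$ and $E'/A'$ lie in $\cA\cap\cU_{1/2}$, so $Z(A')$ is bounded in terms of $Z(E')$. Moreover $Z(A'')$ lies in the first quadrant and $\Im Z(A)\leq\Im Z(E)$, so $Z(A'')$ is bounded. By the support property, the class of $\Phi A$ takes only finitely many values. Thus the Harder--Narasimhan polygon of $E$ is polyhedral on the left, and the filtration exists \cite[Section 3]{Bay}.

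\emph{Step 4: phases.} Let $a\in[\delta,1]$. By \eqref{eq:U} and \eqref{eq:halves}, non-zero objects of $\cA\cap\cU_a$ have phase $>a-\delta$, and non-zero objects of $\cA\cap\cV_a$ have phase $\leq a$. So a semistable $E\in\cA$ of phase $\phi$ lies in $\cV_a$ if $a\geq\phi+\delta$, and in $\cU_a$ if $a<\phi$. Together with $\cA\subset\cU_0\cap\cV_{1+\delta}$ this gives
\[
\Phi E\in\cP'[\phi-2\delta,\phi+2\delta].
\]
The same holds for the summands $\Phi_jE$, which proves the bound on $\|\Phi_jE\|$.

Finally let $A\to E\to B$ split off the first Harder--Narasimhan factor of an arbitrary $E\neq0$. Then $\Hom(\Phi A,\Phi B[-1])=0$, so the map $\Phi A\to\Phi E$ is non-zero. Hence $\phi'^+(\Phi E)\geq\phi^+(E)-2\delta$. The opposite inequality is clear, and $\phi^-$ is treated dually.
\end{proof}

\subsection{Local stability conditions}
Let $L$ be a line bundle on $X$, generated by a finite-dimensional space $V$ of sections. We say that $s\in V$ \emph{kills} $E$ if the morphism $s:E\to E\otimes L$ is zero in $D^b(X)$. In that case $E$ is supported on $\{s=0\}$. A class $\cS$ of objects is \emph{admissible} for $\sigma$ if it is closed under shifts, truncations and tensor products with perfect complexes. For a subspace $W\subset V$, let $\cS_W$ consist of the objects of $\cS$ killed by all of $W$.

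\begin{defn}
We call $\sigma$ \emph{$L$-local on $\cS$} if $|\phi^\pm(E\otimes L)-\phi^\pm(E)|<1$ for all non-zero $E\in\cS$. When $\cS=D^b(X)$ we simply say $L$-local.
\end{defn}

\begin{lemma}\label{lem:local}
Let $\sigma$ be $L$-local on an admissible class $\cS$, and let $E\in\cS$.
\begin{enumerate}
\item $\phi^-(E\otimes L)\geq\phi^-(E)$.
\item Let $A\to E\to B$ be a triangle in $\cS$ with $\phi^-(A)\geq\phi^+(B)$. If $s$ kills $E$, then it kills $A$ and $B$. In particular each $\cS_W$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul complex of $V$ builds $E\otimes L$ by extensions from the objects $E\otimes L^{-j}[j]$ with $j\geq0$. Their phases are at least $\phi^-(E)$, which gives (1). In (2), the map $A\to A\otimes L$ factors through $B\otimes L[-1]$, and the map $B\to B\otimes L$ factors through $A[1]$. Both vanish for phase reasons.
\end{proof}

We say that two stability conditions \emph{agree on} $\cS$ if they give the same $\phi^\pm$ there.

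\begin{prop}\label{prop:unique}
Let $\sigma_1,\sigma_2$ have the same central charge. Suppose that $\cS$ is admissible for both and that both are $L$-local on $\cS$. If they agree on $\cS_W$ for every hyperplane $W\subset V$, then they agree on $\cS$.
\end{prop}

\begin{proof}
We prove that they agree on every $\cS_W$ by descending induction on $\dim W$. Let $W$ have codimension at least two. Take $E,B\in\cS_W$ with $\phi_1^-(E)>\phi$ and $\phi_2^+(B)\leq\phi-1$. For $s\notin W$, the cone $E_s$ of $s:E\to E\otimes L$ is killed by $W+\C s$. Lemma \ref{lem:local}(1) gives $\phi_1^-(E_s)>\phi$, so $\phi_2^-(E_s)>\phi$ by induction. Hence
\[
s^*:\Hom(E\otimes L,B)\to\Hom(E,B)
\]
is bijective. This holds for all non-zero $s$ in a plane which meets $W$ trivially. A determinant of positive degree has a zero on such a plane, so $\Hom(E,B)=0$.

Apply this when $B$ is a truncation of $E$, and when $E$ is a truncation of $B$. For objects of $\cS_W$ we obtain the implications
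\[
\phi_1^->\phi\ \Longrightarrow\ \phi_2^->\phi-1,\qquad
\phi_2^+\leq\phi\ \Longrightarrow\ \phi_1^+\leq\phi+1.
\]
They also hold with the indices exchanged.

Now suppose that $E\in\cS_W$ has $\psi:=\phi_2^-(E)<\phi_1^-(E)$. Let $A\to E\to B$ split off its last $\sigma_2$-factor. Then $\phi_1^-(A)>\psi-1$, so $\phi_1^-(B)>\psi$. Also $\phi_1^+(B)\leq\psi+1$. Thus $B\in\cP_1(\psi,\psi+1]$, which contradicts $Z(B)\in\R_{>0}e^{i\pi\psi}$. By symmetry $\phi_1^-=\phi_2^-$ on $\cS_W$. Since $\cS_W$ is closed under truncations, also $\phi_1^+=\phi_2^+$ there.
\end{proof}

\section{Stability conditions at large volume over a base}

\subsection{Products of projective spaces}
On a product of projective spaces, every coherent sheaf $F$ has a finite resolution by sums of line bundles. Suppose that tensoring by each hyperplane bundle moves a slicing $\cP$ by at most $\epsilon$. Then
\begin{equation}\label{eq:sheaf}
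F\otimes^L\cP(>\phi)\subset\cP(>\phi-C_F\,\epsilon)
\end{equation}
with a constant $C_F$ depending only on $F$.

Let $h_1,\dots,h_n$ be the hyperplane classes of $(\bP^1)^n$, and let $\bH$ be the upper half plane.

\begin{prop}\label{prop:lines}
There is a continuous family $\sigma_\tau\in\Stab((\bP^1)^n)$, $\tau\in\bH^n$, with central charges $\int e^{-\sum\tau_jh_j}\ch$ and the following properties.
\begin{enumerate}
\item It is equivariant under permutations of the factors.
\item $d(\cP_\tau,\cP_\tau\otimes\cO(h_j))\leq1/\Im\tau_j$.
\item If all $\Im\tau_j>n$, then the points are semistable of phase $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma'=(Z',\cP')\in\Stab(M)$ for a variety $M$, and project $M\times\bP^1$ to $M$. Theorem \ref{thm:induce} applies to $\Phi_\cO\oplus\Phi_{\cO(1)}$ with $\delta=0$. It gives a stability condition $\sigma_0$ with central charge $Z_0+Z_1$, where $Z_k=Z'\circ\Phi_{\cO(k)}$. On a semistable object, $Z_0$ and $Z_1$ lie on the same closed ray. Put
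\[
\Omega=\C\setminus\big((-\infty,-1]\cup[0,\infty)\big).
\]
For $\tau\in\Omega$, the principal arguments of $1+\tau$ and $-\tau$ differ by less than $\pi$. Rotate $\sigma_0$ to their bisector and apply Lemma \ref{lem:sector}. We obtain a stability condition $\sigma'\boxtimes\tau$ with central charge
\[
(1+\tau)Z_1-\tau Z_0=Z_1-\tau(Z_0-Z_1).
\]
It is the only one with this charge at distance less than $1/2$ from the rotation of $\sigma_0$. Hence it depends continuously on $(\sigma',\tau)$, and the construction commutes with tensoring by line bundles on $M$.

Starting from a point, we get a continuous family on $(\bP^1)^n$ over the connected set $\Omega^n$, with the stated central charges. At $\tau=(-\frac12,\dots,-\frac12)$ all phases are integers, and the heart is defined by the tilting bundle $(\cO\oplus\cO(1))^{\boxtimes n}$. This stability condition is invariant under permutations. Uniqueness of lifts now gives (1).

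For $n=1$ and $\tau\in\bH$, slope stability satisfies the characterization above. So $\sigma_\tau\otimes\cO(1)=\sigma_{\tau+1}$. This identity passes to the products. By (1), tensoring by $\cO(h_j)$ replaces $\tau_j$ by $\tau_j+1$, for every $j$.

Write the central charge as $A-\tau_nB$ with $A=Z_1$ and $B=Z_0-Z_1$. The form $Q=-\Im(A\overline B)$ vanishes on semistable objects at $\tau_n=-\frac12$. On the kernel of the central charge it equals $-\Im(\tau_n)|B|^2$. By Lemma \ref{lem:path}(2), $Q\geq0$ on semistable objects for $\tau_n\in\bH$. Therefore $|B|\leq|A-\tau_nB|/\Im\tau_n$ on these objects. Lemma \ref{lem:path}(1) gives (2) for $j=n$, and (1) gives it for all $j$.

In (3), $\sigma_\tau$ is $\cO(\sum h_j)$-local by (2). By Lemma \ref{lem:local}(2), the Harder--Narasimhan factors of $\cO_x$ are supported at $x$. They have real central charges, hence integer phases. By induction on $n$, $\cO_x$ has phase $0$ for $\sigma_0$, so its phases for $\sigma_\tau$ lie in $(-1,1)$.
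\end{proof}

From now on $P=\bP^{d_1}\times\dots\times\bP^{d_m}$, with hyperplane classes $H_1,\dots,H_m$. Put
\[
\omega=\sum N_jH_j,\qquad\epsilon=1/\min N_j.
\]

\begin{cor}\label{cor:base}
There is a constant $C$ with the following property. For small $\epsilon$ there is $(Z_P,\cP_P)\in\Stab(P)$ with $Z_P=\int_Pe^{-i\omega}\ch$, such that tensoring by $\cO(H_j)$ moves $\cP_P$ by at most $C\epsilon$, and all zero-dimensional sheaves lie in $\cP_P[-C\epsilon,C\epsilon]$.
\end{cor}

\begin{proof}
Let $q:B=\prod_j(\bP^1)^{d_j}\to P$ be the quotient by $\mathfrak S=\prod_jS_{d_j}$. It is finite and flat. On $B$ take $\sigma_\tau$ with all parameters in the $j$-th block equal to $iN_j$. It is $\mathfrak S$-invariant.

The left adjoint of $\Phi=q^*$ is $q_*(-\otimes\omega_q)$. Its image split-generates, because $F$ is a summand of $q_*q^*F$. The kernel of $\Phi\Phi^L$ is a coherent sheaf on $B\times_PB$. It has a finite filtration by coherent sheaves on the graphs of the elements of $\mathfrak S$. By \eqref{eq:sheaf}, Theorem \ref{thm:induce} applies with $\delta=O(\epsilon)$. Divide the induced central charge by $\deg q$. The remaining assertions follow from \eqref{eq:close}.
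\end{proof}

\subsection{Lifting from the fibers}
Let $\pi:X\to P$ be a morphism and $G$ a tilting bundle over $P$. We also write $H_j$ for $\pi^*H_j$. A vector bundle $G'$ on $X$ is called \emph{projective} if, locally over $P$, it is a summand of a direct sum of copies of $G$. These bundles correspond to the locally projective $\cR$-modules. Since $X$ is smooth, every $\cR$-module has a finite locally projective resolution. So projective bundles generate $\Lambda_X$.

The numbers $\chi(G,S)$, for simple $S\in\cB_G$, are bounded by the dimensions of the fibers of $\cR$. For each projective $G'$ there is $r$ with $0\leq\chi(G',S)\leq r\chi(G,S)$. Hence the simple objects have finitely many classes, and
\[
\cC_G=\{w\in\Hom(\Lambda_X,\R):w(S)>0\text{ for all simple }S\in\cB_G\}
\]
is a non-empty open convex cone. For a projective bundle $G'$ put $w_{G'}(E)=\int_P\ch(\Phi_{G'}E)$.

\begin{lemma}\label{lem:cone}
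The convex cone generated by the functionals $w_{G'}$ contains $\cC_G$.
\end{lemma}

\begin{proof}
The functional $w_{G'}$ differs from $\chi(G',-)$ by the action of $\pi^*\mathrm{td}(P)^{-1}$ on $\Lambda_X\otimes\R$. This action is invertible and fixes the classes of $\cD_0$, so we may work with $\chi(G',-)$. Let $v\in\Lambda_X\otimes\R$ satisfy $\chi(G',v)\geq0$ for all projective $G'$. Since $\cC_G$ is open, it suffices to show that $w(v)\geq0$ for every rational $w\in\cC_G$.

Let $L$ be very ample on $P$ and put $r=\dim P+1$. For $k\geq0$ there is a surjection $\cO^r\to L^k$, and its kernel is a vector bundle. Hence
\[
0\leq\chi(G'\otimes\pi^*L^k,v)\leq r\,\chi(G',v).
\]
The middle term is a polynomial in $k$, so it is constant.

A positive multiple of $w$ has the form $\chi(G_1,-)-\chi(G_2,-)$ with $G_1,G_2$ projective and $\chi(G_1,S)\geq\chi(G_2,S)+\dim P$ for all simple $S$. Consider the maps $G_2\otimes\pi^*L^{-k}\to G_1$ for $k\gg0$. Such a map is split injective near $y\in P$ if and only if the induced maps $\Hom(G_1,S)\to\Hom(G_2,S)$ are surjective for all simple $S$ over $y$. By global generation all tuples of linear maps occur. So failure at $y$ has codimension greater than $\dim P$, and a general map is locally split injective everywhere. Its cokernel is projective. Hence $\chi(G_1,v)\geq\chi(G_2\otimes\pi^*L^{-k},v)=\chi(G_2,v)$.
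\end{proof}

Let $w\in\Hom(\Lambda_X,\C)$ satisfy $\Re w\in\cC_G$. It defines a stability condition $\varsigma_w$ on $\cD_0$, in which $\cB_G$ consists of the objects with phases in $(-\frac12,\frac12)$. We say that $\sigma\in\Stab(X)$ \emph{restricts to} $\varsigma_w$ if every $\varsigma_w$-semistable object is $\sigma$-semistable of the same phase. Divisor classes act nilpotently on $\Lambda_X\otimes\C$, and we put
\[
Z_{\omega,w}(E)=w(e^{-i\omega}E).
\]

\begin{thm}\label{thm:lift}
Let $K$ be a compact set of functionals $w$ with $\Re w\in\cC_G$. There is $N_0$ such that, for all $w\in K$ and all $N_1,\dots,N_m\geq N_0$, there is $\sigma_{\omega,w}\in\Stab(X)$ with the following properties.
\begin{enumerate}
\item Its central charge is $Z_{\omega,w}$.
\item It is $\cO(\sum_{j\in I}H_j)$-local for every $I\subset\{1,\dots,m\}$.
\item It restricts to $\varsigma_w$.
\end{enumerate}
It is determined by (1), (3) and the case $I=\{1,\dots,m\}$ of (2). It depends continuously on $(\omega,w)$.
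\end{thm}

\begin{proof}
For $\theta<1/2$ close to $1/2$, every $w\in K$ can be written as $e^{i\pi\theta}w_++e^{-i\pi\theta}w_-$ with
\[
w_\pm=\frac{\Re w}{2\cos\pi\theta}\pm\frac{\Im w}{2\sin\pi\theta}\in\cC_G.
\]
By Lemma \ref{lem:cone} there are projective bundles $G_1=G,G_2,\dots,G_l$ such that all these $w_\pm$ lie in the interior of the cone spanned by the $w_{G_k}$. So $w=\sum c_kw_{G_k}$, with all $c_k$ in a fixed compact subset of the sector $|\arg z|<\pi\theta$.

Let $\Phi=\bigoplus\Phi_{G_k}$. The image of its left adjoint split-generates, since $G$ is a summand of $\bigoplus G_k$. The functor $\Phi\Phi^L$ is the tensor product with the coherent sheaf $\pi_*\mathcal{E}nd(\bigoplus G_k)$. By Corollary \ref{cor:base} and \eqref{eq:sheaf}, Theorem \ref{thm:induce} applies with $\delta=O(\epsilon)$. We obtain $\sigma_0=(Z_0,\cP_0)\in\Stab(X)$ with
\[
Z_0=\sum_kZ_k,\qquad Z_k=Z_P\circ\Phi_{G_k}=Z_{\omega,w_{G_k}}.
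\]
On a $\sigma_0$-semistable object, the ratios $Z_k/Z_0$ have sum $1$. Each is zero or has argument in $[-2\pi\delta,2\pi\delta]$. So for small $\epsilon$, Lemma \ref{lem:sector} applies to $Z_{\omega,w}=\sum c_kZ_k$. It gives $\sigma=(Z_{\omega,w},\cP)$ with $d(\cP,\cP_0)\leq\theta+O(\epsilon)$.

The functor $\Phi$ commutes with tensoring by $\cO(H_j)$ and sends $\cB_G$ to zero-dimensional sheaves. By \eqref{eq:close} and Corollary \ref{cor:base}, for small $\epsilon$ there is $\theta'<1/2$ with
\begin{equation}\label{eq:open}
d\Big(\cP,\ \cP\otimes\cO\big(\textstyle\sum_{j\in I}H_j\big)\Big)\leq2\theta',\qquad\cB_G\subset\cP[-\theta',\theta'].
\end{equation}
The first inequality gives (2).

For (3), let $F\in\cB_G$ be $\varsigma_w$-stable. It is supported over one point $y\in P$, and $\operatorname{End}F=\C$. So it is killed by the sections of $\cO_P(\sum H_j)$ which vanish at $y$. By Lemma \ref{lem:local}(2), its Harder--Narasimhan factors for $\sigma$ lie in $\cD_0$. They also lie in $\cP(-\frac12,\frac12]$, whose intersection with $\cD_0$ is $\cB_G$ by \eqref{eq:open}. Since $Z_{\omega,w}=w$ on $\cD_0$, the filtration is trivial.

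An object killed by a hyperplane in $H^0(P,\cO(\sum H_j))$ lies in $\cD_0$. So uniqueness follows from Proposition \ref{prop:unique}. The conditions \eqref{eq:open} persist under small deformations of $\sigma$, after increasing $\theta'$ slightly. Thus uniqueness implies continuity.
\end{proof}

By rotating, the theorem also applies when $\Re(e^{-i\pi\psi}w)\in\cC_G$ for an angle $\psi$ which depends continuously on $w$. In that case $\cB_G$ has phases in $(\psi-\frac12,\psi+\frac12)$.

\subsection{The large volume component}\label{sec:component}
Let $\pi$ be finite and $G=\cO_X$. The condition on $w$ is then $\Re w(\cO_x)>0$. So on any smooth projective variety, the charges $\int e^{-B-i\omega}\ch(E)\gamma$ lift to $\Stab(X)$ for large $\omega$ and any algebraic class $\gamma$ with constant term $1$.

The set of allowed $w$ is convex. Hence for each $w$, the stability conditions $\sigma^\pi_{\omega,w}$ with large $\omega$ lie in a component which does not depend on $w$. This component does not depend on $\pi$ either. Indeed, let $\pi'$ be another finite morphism and fix a large class $\omega'$ for it. Uniqueness in Theorem \ref{thm:lift} gives
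\[
\sigma^{\pi\times\pi'}_{\omega+\omega',\,w}=\sigma^{\pi}_{\omega,\ w\circ e^{-i\omega'}}
\]
for all sufficiently large $\omega$. So $\pi$ and $\pi\times\pi'$ define the same component, and so does $\pi'$ by symmetry. We denote it by $\Stab^\circ(X)$.

\section{Flop as a wall-crossing}

Let $f:X\to Y$ be a flopping contraction of a threefold, and let $\pi:X\to Y\subset\bP^n$ be given by $H$. Let $G$ be a tilting bundle for ${}^0\!\Per(X/Y)$ or for ${}^{-1}\!\Per(X/Y)$. We call $w$ \emph{of type $t$} if
\[
w(F)=\chi(F)-t\cdot F\qquad\text{for all }F\in\cD_0.
\]
If $\Im t$ is $f$-ample, such a $w$ defines the usual \emph{slope stability} on $\cD_0$. Its heart $\cP(-1,0]$ consists of sheaves, and $\cP(0)$ consists of the zero-dimensional sheaves.

\subsection{The ample side}

\begin{lemma}\label{lem:slope}
Let $w$ be of type $t$ with $\Im t$ $f$-ample, and suppose that $\Re(e^{-i\pi\psi}w)\in\cC_G$ with $|\psi|<1/2$. Then $\varsigma_w$ is slope stability.
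\end{lemma}

\begin{proof}
Write $\cB_G=\langle\cF[1],\cT\rangle$ for a torsion pair of sheaves. The function $\Re(e^{-i\pi\psi}w)$ is positive on the non-zero quotients of objects of $\cT$. It is negative on the non-zero subsheaves of objects of $\cF$. So for slope stability $\cT$ has phases in $(\psi-\frac12,0]$ and $\cF$ has phases in $(-1,\psi-\frac12)$. The two stability conditions thus have the same heart $\cB_G$ and the same central charge.
\end{proof}

\begin{lemma}\label{lem:points}
Let $\sigma\in\Stab(X)$ be $\cO(H)$-local and restrict to slope stability on $\cD_0$. Then the stable objects of phase $0$ with the class of a point are exactly the sheaves $\cO_x$.
\end{lemma}

\begin{proof}
Let $E$ be such an object. Then $E\otimes\cO(H)$ has the same class as $E$, and it lies in $\cP[0,1)$ by Lemma \ref{lem:local}(1). So it is semistable of phase $0$. Any non-zero map $E\to E\otimes\cO(H)$ is injective in $\cP(0)$, and it is an isomorphism because the central charges agree. Hence $\dim\Hom(E,E\otimes\cO(H))\leq1$, and a hyperplane in $H^0(\bP^n,\cO(1))$ kills $E$. So $E\in\cD_0$, and $E$ is a zero-dimensional sheaf of length one.

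Conversely, $\cO_x$ is semistable of phase $0$. Its stable factors lie in $\cD_0$ by Lemma \ref{lem:local}(2). So they are zero-dimensional sheaves, and $\cO_x$ is stable.
\end{proof}

\begin{lemma}\label{lem:match}
Let $D$ be very ample on $X$. Let $\sigma_1,\sigma_2\in\Stab(X)$ be $\cO(H)$-local with the same central charge. Suppose that $\sigma_1$ restricts to slope stability on $\cD_0$. Suppose that $\sigma_2$ is $\cO(D)$-local and that all points are $\sigma_2$-semistable of phase $0$. Then $\sigma_1=\sigma_2$.
\end{lemma}

\begin{proof}
Let $\cS\subset\cD_0$ be the class of objects killed by a given hyperplane in $H^0(\bP^n,\cO(1))$. It is admissible for both stability conditions by Lemma \ref{lem:local}(2). Tensoring by $\cO(D)$ preserves the heart of slope stability, so $\sigma_1$ is $\cO(D)$-local on $\cS$. An object killed by a hyperplane in $H^0(\cO(D))$ is supported at a point, and $\sigma_1,\sigma_2$ agree on such objects. By Proposition \ref{prop:unique} for $\cO(D)$, they agree on $\cS$. By the same proposition for $\cO(H)$, they are equal.
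\end{proof}

\begin{prop}\label{prop:component}
If $\Re w\in\cC_G$, then $\sigma_{NH,w}\in\Stab^\circ(X)$ for $N\gg0$.
\end{prop}

\begin{proof}
The set of such $w$ is convex, so by continuity it suffices to treat one of them. By Theorem \ref{thm:flop}(2) and its dual, $\cC_G$ contains a real functional $w_0$ of type $B$, where $B$ is a small multiple of an $f$-ample class with the appropriate sign.

Let $D$ be very ample. The systems $|H|$ and $|D|$ define a finite morphism from $X$ to a product of two projective spaces. Apply Theorem \ref{thm:lift} to this morphism and $\cO_X$. For all $N,J\geq N_0$ we obtain $\sigma_2\in\Stab^\circ(X)$ with central charge $Z_{NH+JD,\,w_0}$.

Fix $J$ and put $w=w_0\circ e^{-iJD}$. It is of type $B+iJD$. Hence $\Re w=w_0$ on $\cD_0$, and $\Re w\in\cC_G$. For $N\gg0$, the stability condition $\sigma_1=\sigma_{NH,w}$ given by $\pi$ and $G$ has the same central charge as $\sigma_2$. By Lemmas \ref{lem:slope} and \ref{lem:match}, $\sigma_1=\sigma_2$.
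\end{proof}

\subsection{Crossing the wall}
Let $G$ be a tilting bundle for ${}^0\!\Per(X/Y)$ and $G^\dagger$ one for ${}^{-1}\!\Per(X^\dagger/Y)$. The functor $\Psi$ maps $\cB_G$ onto $\cB_{G^\dagger}$ and commutes with tensoring by $\cO(H)$. Uniqueness in Theorem \ref{thm:lift} therefore gives
\begin{equation}\label{eq:cross}
\Psi\,\sigma_{NH,\,w}=\sigma^\dagger_{NH,\ w\circ\Psi^{-1}}
\end{equation}
for $N\gg0$. Here the right side is constructed on $X^\dagger$ from $G^\dagger$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $w_t(E)=\int e^{-t}\ch(E)\gamma$. It is of type $t$, and $Z_{NH,w_t}=Z_{t+iNH}$. Its values on the simple objects of $\cB_G$ are
\[
w_t(\cO_x)=1,\qquad w_t(\cO_{C_i}(-1))=-t\cdot C_i,\qquad w_t(\omega_C[1])=1+t\cdot C.
\]
So $\Re w_t\in\cC_G$ when $\Re t\in\mathfrak A$. Define $\sigma_T=\sigma_{NH,w_t}$ by Theorem \ref{thm:lift}.

Assertion (1) follows from Lemmas \ref{lem:slope} and \ref{lem:points}. By \eqref{eq:fiberclass}, $w_t\circ\Psi^{-1}$ is of type $t$ on $X^\dagger$. So (2) follows from \eqref{eq:cross} and the same lemmas on $X^\dagger$. Assertion (3) follows from Proposition \ref{prop:component} on $X$ and on $X^\dagger$, and from continuity in $N$.
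\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \cite{Kol}, $X$ and $X'$ are connected by a finite sequence of flops of smooth projective threefolds. By Theorem \ref{thm:A}(3), each flop functor maps the large volume component onto the large volume component. The proof of Lemma \ref{lem:points}, with $H$ very ample, shows that at large volume on $X'$ the stable objects of phase $0$ with the class of a point are the sheaves $\cO_x$ for $x\in X'$. Transport this stability condition to $X$. Flop functors preserve the class of a point, so the last assertion follows.
\end{proof}

\section{Atiyah flop and the quantum central charge}

Let $X$ be Calabi--Yau. Suppose that $f$ contracts an extremal ray, and that its exceptional locus consists of $n$ disjoint $(-1,-1)$-curves $C_j$ of one numerical class $C$. Suppose also that some divisor has degree one on $C$. Let $n_\beta$ be the genus zero Gopakumar--Vafa invariants, so that $n_C=n$ and $n_{kC}=0$ for $k\geq2$. We assume that
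\begin{equation}\label{eq:growth}
|n_\beta|\leq e^{c\,D\cdot\beta}\qquad\text{for some ample }D\text{ and some }c>0.
\end{equation}
This is the usual convergence hypothesis for the genus zero potential.

Put $q^\beta=e^{2\pi iT\cdot\beta}$ and $\gamma=1+\frac1{24}c_2-\frac{\zeta(3)}{(2\pi i)^3}c_3$. The quantum central charge (compare \cite{Iri}) is
\begin{multline}\label{eq:quantum}
Z^\qu_{X,T}(E)=\int_Xe^{-T}\ch(E)\,\gamma\\
+\sum_\beta n_\beta\left(\frac{\beta\cdot(c_1(E)-\rk(E)T)}{(2\pi i)^2}\Li_2(q^\beta)+\frac{2\rk(E)}{(2\pi i)^3}\Li_3(q^\beta)\right).
\end{multline}
Mirror symmetry identifies it with the period of the holomorphic volume form.

For $\beta\notin\R C$, the invariants $n_\beta$ of $X$ and of $X^\dagger$ agree \cite{LR}. If such an invariant is non-zero, then $\beta$ is effective on $X^\dagger$, where $kH-D$ is ample for large $k$. So $D\cdot\beta<kH\cdot\beta$. By \eqref{eq:growth}, for $T=t+iNH$ the sum over these classes converges for large $N$, locally uniformly in $t$. We continue the term $\beta=C$ analytically to all $t$ with
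\[
u:=t\cdot C\ \in\ \Omega=\C\setminus\big((-\infty,-1]\cup[0,\infty)\big).
\]
The same applies to $X^\dagger$, whose flopping class is $C^\dagger=-C$.

\begin{lemma}\label{lem:crepant}
If $u\in\Omega$ and $\Im u<0$, then $Z^\qu_{X,T}=Z^\qu_{X^\dagger,T}\circ\Psi$.
\end{lemma}

\begin{proof}
This is the familiar flop invariance, and we check that it is realized by $\Psi$. The space $\Lambda_X\otimes\mathbb Q$ is spanned by $\cO_{C_1}(-1)$ and the line bundles $L$ with $L\cdot C\in\{0,-1\}$. Indeed, by the Hodge index theorem the products of divisors from $Y$ span all curve classes modulo $C$. On $\cO_{C_1}(-1)$ both sides equal $-u$.

Such a line bundle $L$ is projective for ${}^0\!\Per(X/Y)$. So $\Psi L$ is a line bundle, namely the strict transform of $L$. Put $x=(L-T)\cdot C$. Under the flop the cube of $L-T$ decreases by $nx^3$, its product with $c_2$ increases by $2nx$, and $c_3$ is unchanged \cite{Mor}. The terms with $\beta\notin\R C$ agree.

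By analytic continuation we may take $u\in(-1,0)$. Put $v=u+1$. The inversion formula
\[
\Li_k(e^{2\pi iv})+(-1)^k\Li_k(e^{-2\pi iv})=-\frac{(2\pi i)^k}{k!}B_k(v),
\]
with $B_k$ the Bernoulli polynomials, shows that the difference of the two sides on $L$ is
\[
n\left(\frac{x^3}6-\frac x{12}-\frac x2\Big(v^2-v+\frac16\Big)-\frac13\Big(v^3-\frac32v^2+\frac12v\Big)\right).
\]
This vanishes for the two possible values $x=1-v$ and $x=-v$.
\end{proof}

\begin{thm}[Theorem \ref{thm:C} in the Introduction]\label{thm:atiyah}
For $t$ in any compact subset of $\{t:t\cdot C\in\Omega\}$ and for $N\gg0$, the charges $Z^\qu_{X,T}$ with $T=t+iNH$ lift to a holomorphic family $\sigma^X_T\in\Stab^\circ(X)$. It has the following properties.
\begin{enumerate}
\item If $\Im u>0$, all points of $X$ are stable, and $\sigma^X_T\otimes L=\sigma^X_{T+L}$ for every line bundle $L$. The family extends to $T=B+i(NH+JD)$ for $B$ bounded, $D$ very ample, and all sufficiently large $N$ and $J$.
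\item If $\Im u<0$, then $\Psi\sigma_T^X=\sigma_T^{X^\dagger}$, where the right side is the corresponding family of $X^\dagger$.
\item If $\Im u>0$, the family can be continued counterclockwise around $u=0$. After one turn, $\sigma^X_T$ becomes $\big(\prod_j\mathrm T_{\cO_{C_j}(-1)}\big)\,\sigma^X_T$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $w_{t,N}=Z^\qu_{X,T}\circ e^{iNH}$, so that $Z^\qu_{X,T}=Z_{NH,w_{t,N}}$. The functional $w_{t,N}$ is given by \eqref{eq:quantum} with $T$ replaced by $t$ everywhere except inside $q^\beta$. Hence it converges as $N\to\infty$, locally uniformly in $t$. It is of type $t$, because the instanton terms vanish on $\cD_0$.

Its values on the simple objects of ${}^0\!\Per(X/Y)\cap\cD_0$ are $1$, $-u$ and $1+u$. For $u\in\Omega$ these lie in an open half plane, centered at an angle $|\psi|<1/2$ which depends continuously on $u$. The rotated form of Theorem \ref{thm:lift} now gives $\sigma^X_T$. The family is continuous with holomorphic central charge, so it is holomorphic. It lies in $\Stab^\circ(X)$ by Proposition \ref{prop:component}.

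If $\Im u>0$, then $\sigma^X_T$ restricts to slope stability by Lemma \ref{lem:slope}, and points are stable by Lemma \ref{lem:points}. The central charge, the restriction to $\cD_0$ and $\cO(H)$-locality characterize $\sigma^X_T$. All three are compatible with tensoring by $L$, which gives the identity in (1). For $\omega=NH+JD$, the functionals $Z^\qu_{X,B+i\omega}\circ e^{i\omega}$ converge as $\min(N,J)\to\infty$. So Theorem \ref{thm:lift}, for the finite morphism given by $|H|$ and $|D|$, lifts these charges for all large $N$ and $J$. By Lemma \ref{lem:match} the two lifts agree when $J$ is fixed and $N\gg0$. This proves (1).

If $\Im u<0$, then $\Psi\sigma^X_T$ restricts to slope stability on $X^\dagger$, by \eqref{eq:fiberclass}, \eqref{eq:cross} and Lemma \ref{lem:slope}. Its central charge is $Z^\qu_{X^\dagger,T}$ by Lemma \ref{lem:crepant}. Uniqueness gives (2).

For (3), first cross the interval $-1<u<0$ downwards. By (2) the family becomes $\Psi^{-1}\sigma^{X^\dagger}_T$. The family of $X^\dagger$ extends upwards across $0<u<1$. By (2) with the roles exchanged, it becomes $\Psi'^{-1}\sigma^X_T$, where $\Psi':D^b(X^\dagger)\to D^b(X)$ is the flop functor in the other direction. So the monodromy is $(\Psi'\Psi)^{-1}$. By \cite{To2} this is the product of the spherical twists along the $\cO_{C_j}(-1)$.
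\end{proof}

\begin{remark}
Suppose that $X$ is homologically mirror to a compact symplectic manifold $\check X$, as in \cite{GHHPS}. The Novikov field is abstractly isomorphic to $\C$, so our theorems give stability conditions on the split-closed derived Fukaya category of $\check X$. The half turn in Theorem \ref{thm:atiyah}(2) is then the counterpart on $\check X$ of the A-flop of stability conditions in \cite{FHLY}. Part (3) is the counterpart of the relation between two A-flops and a Dehn twist in \cite[Proposition 1.1]{FHLY}. It remains open whether the stable objects are represented by special Lagrangians.
\end{remark}

\end{document}
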